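\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\Neg}{Neg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Var}{Var}

\title[Good minimal models for smooth foliations]{Good minimal models for smooth co-rank one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth co-rank one foliation on a projective manifold has a Mori fibre space or a good minimal model unless, up to an \'etale cover and a birational map, it is the product of a Hilbert modular foliation with a variety. In particular, its canonical ring is always finitely generated.
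\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to decide which smooth co-rank one foliations admit a good minimal model. Cascini and Spicer \cite{CS26}, extending the threefold case \cite{Spi20}, proved that the Minimal Model Program (MMP) for such a foliation $\F$ ends with a minimal model if $K_\F$ is big, and with a Mori fibre space if $K_\F$ is not pseudo-effective. We remove the assumption on $K_\F$, and we show that the canonical class of the minimal model is semi-ample, apart from one explicit family of exceptions.

Let $\DD$ be the unit disc. We say that a foliation $\F$ on $X$ is {\bf of modular type} if a finite \'etale cover of $X$ is birational to $X_0\times(\DD^m/\Gamma)$ in such a way that $\F$ is given by $dz_1=0$. Here $X_0$ is a smooth projective variety, possibly a point, $m\ge2$, and $\Gamma\subset\Aut(\DD)^m$ is an irreducible torsion free cocompact lattice.

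\begin{theorem}[= Theorem \ref{t_main}]\label{intro_main}
Let $\F$ be a smooth co-rank one foliation on a smooth projective variety $X$.

Then there is a $K_\F$-MMP $\phi\colon X\dashrightarrow X'$ whose output $\F':=\phi_*\F$ satisfies the following:
\begin{enumerate}
\item if $K_\F$ is not pseudo-effective, then $\F'$ admits a Mori fibre space;
\item if $K_\F$ is pseudo-effective and $\F$ is not of modular type, then $K_{\F'}$ is semi-ample;
\item if $K_\F$ is pseudo-effective and $\F$ is of modular type, then $K_{\F'}$ is nef and $\kappa(K_\F)=-\infty$.
\end{enumerate}
In particular, $\F$ has a good minimal model if and only if $\kappa(K_\F)\ge0$, and the ring $\bigoplus_{k\geq 0}H^0(X,kK_\F)$ is always finitely generated.
\end{theorem}

Item (1) is due to \cite{CS26}. Applied to a product, item (2) contains the existence of good minimal models for non-uniruled varieties. Accordingly, our proof uses the theorems on minimal models and abundance in the recent preprints \cite{OAIa,OAIb}, which we state as Theorem \ref{t_classical}. The case of general type does not depend on them.

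\begin{theorem}[= Theorem \ref{t_big}]
If $K_\F$ is big, then the $K_\F$-MMP ends with a model on which $K_{\F'}$ is semi-ample. Thus, $\F$ has a projective canonical model.
\end{theorem}

Theorem \ref{intro_main} is a higher dimensional counterpart of the results of Brunella and McQuillan on surfaces \cite{Bru97,Bru03,McQ08}. Foliations with trivial canonical class were classified by Touzet \cite{Tou08}, and foliations with a compact leaf were studied in \cite{CLPT18}.

Semi-ampleness is a stronger conclusion than the equality of the Kodaira and numerical dimensions, and both of our hypotheses are needed for it. It fails for foliated surfaces of general type with canonical singularities \cite{McQ08}. Example \ref{ex} gives a smooth foliation of higher co-rank whose canonical class is nef and abundant, but whose canonical ring is not finitely generated. We do not know whether there is a smooth example of general type.

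\subsection*{Sketch of proof}
Let $N$ be the normal bundle, so that $K_\F=K_X+N$. We first show that $N$ becomes nef after adding a nef line bundle of degree zero on all rational curves. This reduces the existence of a minimal model to the MMP for generalised pairs.

Semi-ampleness is proved by comparing $K_\F$ with $\pm N$. If no class $K_{\F'}-\epsilon N$ is nef, then $\F'$ is transverse to a conic bundle and $K_{\F'}$ comes from the canonical class of the base. If no class $K_\F+\epsilon N$ is pseudo-effective, then Touzet's structure theorem \cite{Tou16} leads to a product decomposition.

In the remaining case we take the largest fibration whose base is controlled by $K_\F$. This is a variant of Campana's core \cite{Cam04}. The main point is that $N$ is numerically trivial on its general fibre. Otherwise $\F$ is transversely affine and has a compact leaf, and we reach a contradiction by moving this leaf. Then $K_{\F'}+\epsilon N$ is abundant, the cone theorem of \cite{CS26} shows that it is nef, and a theorem of Kawamata applies.

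\section{Preliminaries}

\subsection{Notation}
We work over $\CC$. We write line bundles additively and usually omit pull-backs. A {\bf model} of a projective variety is a smooth projective variety with a birational morphism onto it. A {\bf fibration} is a surjective morphism with connected fibres. We write $\Neg(D)$ for the negative part of the divisorial Zariski decomposition of $D$, and $\kappa_\sigma$ for the numerical dimension \cite{Nak04}.

A class $\alpha$ {\bf dominates} $\beta$, written $\alpha\succeq\beta$, if $\alpha-\epsilon\beta$ is pseudo-effective for some $\epsilon>0$. The classes dominated by a pseudo-effective class form a convex cone.

Given an ample divisor $H$ on a variety of dimension $d\ge2$, we set $q(\alpha,\beta):=\alpha\cdot\beta\cdot H^{d-2}$. By the Hodge index theorem,
\begin{equation}\label{e_hodge}
\alpha\not\equiv0,\quad q(\alpha,\alpha)=q(\alpha,\beta)=0,\quad q(\beta,\beta)\ge0
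\quad\Longrightarrow\quad\beta\in\mathbb R\alpha .
\end{equation}
By the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV92}, if $C$ is a smooth, possibly empty, curve on a smooth projective surface $S$, then no line subsheaf of $\Omega^1_S(\log C)$ is big.

\subsection{The classical MMP}

\begin{theorem}\label{t_classical}
\begin{enumerate}
\item If $(V,\Delta)$ is a projective log canonical pair with rational boundary and $K_V+\Delta$ is nef, then $K_V+\Delta$ is semi-ample.
\item If $V$ is smooth and projective, $M$ is a nef divisor and $K_V+M$ is pseudo-effective, then some $(K_V+M)$-MMP terminates.
\end{enumerate}
\end{theorem}

Item (1) is the main theorem of \cite{OAIa}. Item (2) follows from the existence of minimal models for generalised log canonical $\Q$-pairs \cite{OAIb} and \cite[Theorem A]{TX24}.

\begin{theorem}[Kawamata]\label{t_kaw}
Let $V$ be a projective klt variety.
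\begin{enumerate}
\item If $D$ is a nef $\Q$-Cartier divisor and $aD-K_V$ is nef and abundant for all $a\gg0$, then $D$ is semi-ample \cite[Theorem 6.1]{Kaw85a}, \cite{Fuj11}.
\item If $f\colon V\to Z$ is a fibration of smooth varieties whose geometric generic fibre $G$ has a good minimal model, then $\kappa(K_{V/Z})\ge\kappa(G)+\Var(f)$ \cite[Theorem 1.1]{Kaw85b}.
\item Every $K_V$-negative extremal ray contains a rational curve $C$ with $-K_V\cdot C\le2\dim V$. If its contraction is birational with fibres of dimension at most one, then we may take $-K_V\cdot C<2$ \cite[Theorem 1]{Kaw91}.
\end{enumerate}
\end{theorem}

\subsection{Special varieties}
A smooth projective variety $G$ is {\bf special} if, for every $p>0$, no line subsheaf of $\Omega^p_G$ has Iitaka dimension $p$. This holds if $\kappa(K_G+\Delta)=0$ for some reduced, possibly zero, snc divisor $\Delta$ \cite{Cam04,Cam11}.

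\begin{lemma}\label{l_special}
Let $G$ be special. Then
\begin{enumerate}
\item every linear representation of $\pi_1(G)$ has virtually abelian image;
\item every nef line subsheaf of $\Omega^1_G$ is numerically trivial; and
\item if $\tau\equiv0$ is a non-torsion line bundle, then $H^1(G,\tau)=0$ and $H^0(G,\Omega^1_G\otimes\tau)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is \cite[Theorem 7.8]{Cam04}. A nef line subsheaf of $\Omega^1_G$ has numerical dimension at most one by Bogomolov--Sommese, so (2) is \cite[Theorem A]{PRT22}.

The groups in (3) are the Hodge summands of $H^1(\pi_1(G),\CC_\chi)$, where $\chi$ is the unitary character of $\tau$. A class in this group defines an affine action on $\CC$ with linear part $\chi$. By (1), a subgroup of finite index acts through an abelian group. This group has a fixed point because $\chi$ has infinite order, so the class is zero.
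\end{proof}

\subsection{Foliations}
From now on $\F$ is a smooth co-rank one foliation on a smooth projective variety $X$ of dimension at least two, and $N$ is its normal bundle. By Bott's theorem, $c_1(N)^2=0$ and $N$ is flat along the leaves. A compact leaf $L$ satisfies $L|_L=N|_L\equiv0$. Hence $L$ is nef and, by \eqref{e_hodge}, $N\equiv cL$ for some $c\in\Q$.

The following collects \cite[Theorems 4.2, 4.6 and 5.1, Proposition 4.5 and Lemma 4.8]{CS26}.

\begin{theorem}[Cascini--Spicer]\label{t_cs}
The $K_\F$-MMP can be run, and it can be chosen to terminate if $K_\F$ is big or not pseudo-effective. Its steps are $N$-trivial steps of a $K_X$-MMP. If $(X',\F')$ is the result of finitely many birational steps, then
\begin{enumerate}
\item $X'$ is $\Q$-factorial and terminal, and $X'$ and $\F'$ are smooth in codimension two;
\item the conormal sheaf of $\F'$ is locally generated by the differential of a holomorphic function, and has degree zero on curves tangent to $\F'$; and
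\item if $\Delta\ge0$ is a $\Q$-divisor and $(\F',\Delta)$ is log canonical, then every $(K_{\F'}+\Delta)$-negative extremal ray is spanned by a rational curve tangent to $\F'$.
\end{enumerate}
\end{theorem}

By a minimal model of $\F$ we mean such a pair $(X',\F')$ with $K_{\F'}$ nef. The normal bundles of $\F$ and $\F'$ agree on a common model, and we denote both by $N$. Restricting the differential in (2) to the normalisation of a rational curve $C\subset X'$ gives
\begin{equation}\label{e_rat}
N\cdot C=0\quad\text{or}\quad N\cdot C\ge2.
\end{equation}
Since $N^2=0$, the contraction of an $N$-positive extremal ray of $X'$ has fibres of dimension at most one.

A rational map from $X$ onto a projective variety is {\bf dominated} if, on a model resolving it, $K_\F$ dominates the pull-back of an ample divisor.

\begin{lemma}\label{l_slope}
If $K_\F$ is pseudo-effective, then it dominates every line subsheaf of $\Omega^1_\F$. If moreover $K_\F\succeq\pm N$, then it dominates every line subsheaf of $(\Omega^1_X)^{\otimes k}\otimes\cO(lN)$, for all $k\ge0$ and $l\in\mathbb Z$.
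\end{lemma}
\begin{proof}
Let $\gamma$ be a movable curve class. If the maximal destabilising subsheaf of $T_\F$ has positive $\gamma$-slope, then it is a foliation with rationally connected leaves by \cite[Theorem 1.1]{CP19}. This gives a free rational curve $C$ tangent to $\F$, and $K_\F\cdot C=K_X\cdot C<0$, which is impossible. Thus $\mu_{\gamma,\min}(\Omega^1_\F)\ge0$, and so $\mu_{\gamma,\max}(\Omega^1_\F)\le K_\F\cdot\gamma$.

Now $\Omega^1_X$ is an extension of $\Omega^1_\F$ by $-N$, and $\mu_{\gamma,\max}$ is additive in tensor products \cite{GKP16}. Both claims follow from the duality between movable curves and pseudo-effective divisors \cite{BDPP13}.
\end{proof}

\subsection{Transverse structures}\label{s_transverse}
Cover $X$ by charts on which $\F$ is given by submersions $z_i$, with $z_i=g_{ij}(z_j)$. Let $W\to X$ be a morphism from a smooth projective variety. The forms $dz_i$ define $\omega\in H^0(W,\Omega^1_W\otimes N)$.

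Let $\mathcal A_1$ and $\mathcal A_2$ be the affine bundles on $W$ whose sections are the collections $u=(u_i)$ and $v=(v_i)$ satisfying
\[
u_j=g'u_i+\frac{g''}{g'},\qquad
v_j=(g')^2v_i+\Bigl(\frac{g''}{g'}\Bigr)'-\frac12\Bigl(\frac{g''}{g'}\Bigr)^2,
\]
where the derivatives of $g=g_{ij}$ are evaluated at $z_j$. Then $\mathcal A_k$ is classified by an element $a_k\in H^1(W,-kN)$. It has a rational section with poles bounded by $D_k\ge0$ exactly when $a_k$ vanishes in $H^1(W,D_k-kN)$.

A rational section $u$ defines the meromorphic connection $d+u_i\,dz_i$ on $N$, with curvature $du\wedge dz$. In particular, if $N\not\equiv0$ on $W$, then $a_1\ne0$ and $\omega\neq0$. If $u$ and $v$ have poles bounded by $D_1$ and $D_2$, then the rules above show that the classical Riccati form
\begin{equation}\label{e_theta}
\theta:=du-\bigl(\tfrac12u^2+v\bigr)dz
\end{equation}
satisfies $\theta_j=g'\theta_i$. Thus it defines a map $\cO(N-D)\to\Omega^1_W$, where $D:=\max\{2D_1,D_2\}$.

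The foliation defined by a rational $1$-form $\eta$ is {\bf transversely affine} if $d\eta=\beta\wedge\eta$ for a closed rational form $\beta$. This does not depend on the choice of $\eta$. The conditions on $\beta$ are affine linear, so by taking traces they may be checked after a finite extension of function fields. If $\omega\ne0$ and $du\wedge dz=0$, then the foliation defined by $\omega$ is transversely affine: take $\eta=dz/s$ and $\beta=-ds/s-u\,dz$, where $s$ is a rational section of $N$.

\section{Positivity of the normal bundle}

\begin{lemma}\label{l_index}
Let $\alpha$ be a divisor on a smooth projective variety $W$ of dimension $d\ge2$. Suppose that $\alpha^2\cdot H_1\cdots H_{d-2}\ge0$ for all ample divisors $H_i$ on all models of $W$, and that $\alpha\cdot H_0^{d-1}>0$ for some nef divisor $H_0$.

Then $\alpha$ is pseudo-effective. If it is not nef, then there is a model of $W$ on which the restriction of $\alpha$ to a general complete intersection surface is big and not nef.
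\end{lemma}
\begin{proof}
By the Hodge index theorem, $\alpha\cdot H_1\cdots H_{d-1}$ never vanishes for ample classes $H_i$ on a model. By continuity it is always positive, so $\alpha$ is pseudo-effective by \cite{BDPP13}.

If $\alpha\cdot C<0$, choose a model with a prime divisor $\Sigma$ mapping onto $C$. For a general complete intersection surface $S$ we have $\alpha\cdot(\Sigma\cap S)<0$. So the Zariski decomposition $\alpha|_S=P+E$ has $E\ne0$, and $P^2=(\alpha|_S)^2-E^2>0$.
\end{proof}

The next result refines Druel's theorem that either $N$ is pseudo-effective or $-N$ is nef \cite[Theorem 1.2]{Dru24}.

\begin{proposition}\label{p_normal}
Let $W\to X$ be a morphism from a smooth projective variety of dimension $d\ge2$ on which $N$ is not nef.

Then there is a nef line subsheaf $\Lambda\not\equiv0$ of $\Omega^1_W$ such that $N+\Lambda$ is nef and $\Lambda$ has degree zero on every rational curve. If $N$ is not pseudo-effective on $W$, we may take $\Lambda=-N$.
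\end{proposition}
\begin{proof}
We may blow up $W$ along smooth centres, since a line bundle of degree zero on rational curves descends through such blow-ups.

We first construct a line subsheaf $\Lambda\subset\Omega^1_W$ satisfying the hypotheses of Lemma \ref{l_index}. Since $N^2=0$ and $N\not\equiv0$, one of $\pm N$ satisfies them. If $-N$ does, we take $\Lambda=-N$, embedded by $\omega$.

Otherwise $N$ is pseudo-effective, and we may assume that $N|_S$ is big and not nef, where $S$ is a very general complete intersection surface of large degree. The class $N-\Neg(N)$ is nef on $S$, and the components of $\Neg(N)$ cut out distinct integral curves on $S$. Hence the Zariski decomposition has the form $N|_S=P+E|_S$ for a $\Q$-divisor $0\le E\le\Neg(N)$.

Miyaoka's vanishing theorem \cite{Miy80} gives $H^1(S,\lfloor kE\rfloor-kN)=0$ for $k=1,2$. There are only finitely many possibilities for $\lfloor kE\rfloor$, so Serre vanishing gives $H^1(W,\lfloor kE\rfloor-kN)=0$ when the degree of $S$ is large. We obtain rational sections $u$ and $v$ of $\mathcal A_1$ and $\mathcal A_2$ with poles bounded by $\lfloor E\rfloor$ and $\lfloor2E\rfloor$.

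The form $\theta$ of \eqref{e_theta} is non-zero. Otherwise $N$ would be flat away from $E$, so its class would be a combination of components of $E$, whereas $P\cdot N|_S=P^2>0$. Note also that $N-2E$ has positive degree on $S$, since $(P-E|_S)^2=(N|_S)^2=0$ and $(P-E|_S)\cdot P>0$.

We now pass to a model on which the fractional ideals $(1,u_i)$, $(1,v_i)$ and $(1,u_i^2,v_i)$ are invertible. Write the last one as $\cO(D)$ and set $\Lambda:=N-D$. Then $\theta$ embeds $\Lambda$ in $\Omega^1_W$. As $D$ pushes forward to a divisor bounded by $2E$, the class $\Lambda$ has positive degree with respect to the pull-back of the previous polarisation. The leading polar parts of $u^2$ and $v$ are sections of $(D-2N)|_{D_{\rm red}}$ without common zeros. Thus $D-2N$ is nef on the support of $D$, and
\[
\Lambda^2=D\cdot(D-2N)
\]
is non-negative against ample classes on every model. This completes the construction.

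\medskip

By Bogomolov--Sommese, $\Lambda$ is not big on a general complete intersection surface of any model. Lemma \ref{l_index} implies that $\Lambda$ is nef, and then $q(\Lambda,\Lambda)=0$. If $\Lambda=N-D$, it follows that $D-2N$ is numerically trivial on the support of $D$. Hence $N+\Lambda=2N-D=2\Lambda+D$ is nef.

Finally, suppose that $\Lambda\cdot C>0$ for a rational curve $C$. Then the map $\Lambda\to\Omega^1_W$ restricts to zero on the normalisation of $C$. Choose a model with a smooth prime divisor $\Sigma$ mapping onto $C$. The map also restricts to zero on $\Sigma$, so $\Lambda+\Sigma$ is a subsheaf of $\Omega^1(\log\Sigma)$. But $q(\Lambda,\Sigma)>0$, so $\Lambda+\Sigma$ is big on a general complete intersection surface. This contradicts Bogomolov--Sommese.
\end{proof}

\section{The normal bundle on special fibres}

\subsection{Transversely affine structures}

\begin{definition}
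Let $G\to X$ be a morphism from a smooth projective variety. We say that $G$ is {\bf $N$-special} if, for all $k\ge0$ and $l\in\mathbb Z$, no line subsheaf of $(\Omega^1_G)^{\otimes k}\otimes\cO(lN)$ has two linearly independent sections.
\end{definition}

An $N$-special variety is special and has $\kappa(G)\le0$. Its finite \'etale covers are $N$-special, as we see by multiplying together the Galois conjugates of the members of a pencil.

\begin{proposition}\label{p_affine}
Suppose that $G$ is $N$-special and that $N\not\equiv0$ on $G$.

Then $N|_G$ is nef and is not numerically equivalent to a semi-ample $\Q$-divisor. Moreover, the foliation defined by $\omega$ on $G$ is transversely affine and has no non-constant rational first integral.
\end{proposition}
\begin{proof}
Clearly $\dim G\ge2$. By Proposition \ref{p_normal} and Lemma \ref{l_special}(2), $N$ is nef. We may freely replace $G$ by a finite \'etale cover.

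\medskip

\emph{Step 1.} Let $k\in\{1,2\}$ be such that $a_k\ne0$. We find an effective divisor $D_k\equiv c_kN$, with $0<c_k\le k/2$, such that $a_k$ vanishes in $H^1(G,D_k-kN)$ and $kN-D_k$ is trivial on $D_k$. The method goes back to Bogomolov and Mumford.

Let $0\to\cO\to V_k\to\cO(kN)\to0$ be the extension given by $a_k$. Its discriminant is zero. If $V_k$ is stable, then it is projectively unitary flat \cite{UY86}, and by Lemma \ref{l_special}(1) it decomposes on a finite \'etale cover. So we may assume that $V_k$ is not stable.

Then $V_k$ has a saturated subsheaf $\cO(kN-D_k)$, where $D_k\ge0$ and $kN-2D_k$ has non-negative degree. This inclusion shows that $a_k$ vanishes in $H^1(G,D_k-kN)$, so $D_k\ne0$. The zero scheme $T$ of the inclusion has class $D_k\cdot(D_k-kN)$. Hence $(kN-2D_k)^2=4[T]$, and $kN-2D_k$ lies in the closed positive cone of $q$. Therefore
\[
-2q(N,D_k)=q(N,kN-2D_k)\ge0.
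\]
As $N$ is nef, we get $q(N,D_k)=0$ and $q(D_k,D_k)=\deg T\ge0$. By \eqref{e_hodge}, $D_k\equiv c_kN$ and $T=\emptyset$. We obtain an exact sequence
\begin{equation}\label{e_seq}
0\to\cO(kN-D_k)\to V_k\to\cO(D_k)\to0 .
\end{equation}
Along $D_k$ the first term coincides with $\cO\subset V_k$, as required. If $a_2=0$, we set $D_2=0$ and $c_2=0$.

\medskip

\emph{Step 2.} We show that $N$ is not numerically semi-ample. Otherwise it is numerically a positive multiple of the fibre of a fibration $f\colon G\to C$ onto a curve, and $D_1$ is a rational combination of fibres. A multiple of $N-D_1$ has the form $f^*A+\tau$, with $A$ ample and $\tau\equiv0$. The unitary flat bundle $\tau$ is trivial on the support of one fibre, hence also on the nearby fibres. So a multiple of $\tau$ comes from $C$, and $\kappa(N)=1$. This is impossible, since $G$ is $N$-special.

It follows that there is no rational first integral. Indeed, the members of the corresponding pencil lie locally in level sets of the $z_i$. Thus the pencil has no base points and $N$ is numerically trivial on its members. By \eqref{e_hodge}, $N$ would be numerically semi-ample.

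\medskip

\emph{Step 3.} We show that we may take $D_2$ to be a multiple of $D_1$. Call a {\bf block} an effective $\Q$-divisor $B\equiv N$ with connected support. Every component of a block is $q$-orthogonal to $N$. As in Zariski's lemma, it follows that distinct blocks are disjoint and that each $D_k$ is a combination of blocks.

A line bundle $\tau\equiv0$ which is torsion on the support of a block $B$ is torsion (cf.\ \cite{Tot00}). Otherwise the kernel of $\operatorname{Pic}^0(G)\to\operatorname{Pic}(B_{\rm red})$ contains a non-zero abelian variety. Dually, a non-constant morphism from $G$ to an abelian variety maps $B$ to a point. By \eqref{e_hodge}, the pull-back of an ample divisor is proportional to $N$, contradicting Step 2.

If there is only one block, we are done. Let $B_1\neq B_2$ be blocks. By Step 2, $B_1-B_2$ is not torsion, so there is no third block. A line bundle numerically equivalent to $cN$, with $c\ne0$, which is trivial on the support of $B_1$ is $\Q$-linearly equivalent to $cB_2$, and symmetrically. In particular, it cannot be trivial on both supports. Applying this to $kN-D_k$, we see that each $D_k$ is a multiple of a single block.

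It remains to treat the case $D_1=c_1B_1$ and $D_2=c_2B_2\neq 0$. Then
\[
N\sim_\Q c_1B_1+(1-c_1)B_2,\qquad 2N\sim_\Q(2-c_2)B_1+c_2B_2 .
\]
Thus $2c_1+c_2=2$, which forces $c_1=1/2$ and $c_2=1$. Now $N-2D_1$ is numerically trivial and not torsion, so \eqref{e_seq} splits for $k=1$ by Lemma \ref{l_special}(3). Using the other summand in Step 1 replaces $D_1$ by $\frac12B_2$.

\medskip

\emph{Step 4.} By Step 3, $D:=\max\{2D_1,D_2\}\equiv cN$ with $c\le1$. Choose $u$ and $v$ with poles bounded by $D_1$ and $D_2$. If $du\wedge dz=0$, then we are done. Otherwise $\theta$ embeds the nef line bundle $N-D$ in $\Omega^1_G$. By Lemma \ref{l_special} this line bundle is torsion, and we may assume that it is trivial.

Let $s\in H^0(G,N)$ have divisor $D$. Then $\alpha:=s\theta$ is a holomorphic $1$-form, hence closed. Differentiating $\alpha\wedge dz=s\,du\wedge dz$ gives $ds\wedge du\wedge dz=0$. Thus $ds\wedge dz$ and $s\,\alpha\wedge dz\neq 0$ are global sections of the same line subsheaf of $\Omega^2_G\otimes\cO(2N)$. Since $G$ is $N$-special, $ds\wedge dz=\lambda s\,\alpha\wedge dz$ for some $\lambda\in\CC$. The form $\eta=dz/s$ satisfies $d\eta=-\lambda\alpha\wedge\eta$, so the foliation is transversely affine.
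\end{proof}

\begin{lemma}\label{l_spread}
Let $W\to B$ be a fibration on a model of $X$, with very general fibre $G$. If $G$ is $N$-special and $N|_G\not\equiv0$, then $\F$ has a compact leaf.
\end{lemma}
\begin{proof}
We first show that $\F$ is transversely affine. Let $\eta$ be a rational form defining $\F$ and let $(y_i)$ be a transcendence basis of $\CC(B)$. Write $d\eta=\beta\wedge\eta$. The form $\beta$ is unique up to a multiple of $\eta$, and $d\beta\wedge\eta=0$.

A very general fibre, with these data, is isomorphic as a scheme to the geometric generic fibre. By Proposition \ref{p_affine} and by taking traces, we may therefore choose $\beta$ with $d\beta|_G=0$. Then $d\beta=\sum\gamma_i\,dy_i\wedge\eta$ for some rational functions $\gamma_i$. Differentiating gives
\[
\sum(d\gamma_i+\gamma_i\beta)\wedge dy_i\wedge\eta=0,
\]
and so $d(\gamma_i\eta)|_G=0$ for each $i$.

If all the $\gamma_i$ vanish, then $\beta$ is closed. Otherwise we replace $\eta$ by some $\gamma_i\eta\ne0$. Then $d\eta|_G=0$ and we may choose $\beta=\sum\beta_i\,dy_i$. The equation $d\beta\wedge\eta=0$ shows that each $\beta_i|_G$ is a first integral. By Proposition \ref{p_affine}, $\beta_i\in\CC(B)$. So $d\beta$ comes from $B$, and the same equation gives $d\beta=0$ because $\eta|_G\neq0$.

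In a chart, write $\eta=f_i\,dz_i$ and $df_i/f_i-\beta=u_i\,dz_i$. Then $u$ is a rational section of $\mathcal A_1$ over $X$ with $du\wedge dz=0$, so its polar divisor is invariant. This divisor is non-zero because $N\not\equiv0$.
\end{proof}

\subsection{Compact leaves}

The first half of the next proof follows the method of Miyaoka and Kawamata for abundance in numerical dimension one, cf.\ \cite{Kaw92}.

\begin{lemma}\label{l_cy}
Let $(V,L)$ be a projective plt pair, where $L\neq0$ is a reduced Cartier divisor and $K_V+L\sim_\Q0$. Suppose that some line bundle which is numerically a positive multiple of $L$ is trivial on $L$.

Then $L$ is numerically semi-ample.
\end{lemma}
\begin{proof}
We may assume that $e:=\dim L\ge1$. After taking the index one cover we may also assume that $K_V+L\sim0$. The components of $L$ are then disjoint, with canonical singularities and trivial canonical bundle. Note that $L|_L\equiv0$.

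Suppose first that a component $L_1$ has normal bundle of finite order $r$. Take an analytic neighbourhood retracting onto $L_1$, and its cyclic \'etale cover of degree $r$ which trivialises this normal bundle. Let $S$ be the preimage of $L_1$ and let $S_k$ be the scheme $kS$. We show by induction that $\cO(S)$ is trivial on each $S_k$. Consider
\[
0\to\omega_S\to\omega_{S_{k+1}}=\cO_{S_{k+1}}(kS)\to\cO_{S_k}(kS)\to0 .
\]
The map $H^1(\omega_S)\to H^1(\omega_{S_{k+1}})$ is dual to $H^{e-1}(\cO_{S_{k+1}})\to H^{e-1}(\cO_S)$. The latter is onto, because $H^{e-1}(S,\CC)\to H^{e-1}(\cO_S)$ is onto \cite[Theorem 12.3]{Kol95}. So if $s$ trivialises $\cO_{S_k}(S)$, then $s^k$ lifts to $S_{k+1}$. The $k$-th root of this lift which extends $s$ trivialises $\cO_{S_{k+1}}(S)$.

Taking norms, we see that $rL_1$ is trivial on all the thickenings of $L_1$. Hence $h^0(\cO_{jrL_1}(jrL_1))\ge j$, and $h^0(V,jrL_1)\ge j-h^1(\cO_V)$. So a multiple of $L_1$ moves. As $L_1|_{L_1}\equiv0$, the divisor $L_1$ is semi-ample, and $L$ is proportional to it by \eqref{e_hodge}.

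Suppose now that no component has torsion normal bundle. By assumption there are $k>0$ and $\tau\equiv0$ such that $kL+\tau$ is trivial on $L$. Then $jL+\tau$ is non-torsion on each component of $L$ for $0\le j<k$. The variety $V$ and the components of $L$ have rational singularities and special resolutions. Lemma \ref{l_special}(3) gives $H^1(V,\tau)=0$ and $H^1(L,jL+\tau)=0$ for these $j$.

Thus $H^1(V,(k-1)L+\tau)=0$, and $|kL+\tau|$ has a member $L_2$ disjoint from $L$. For small rational $\delta>0$ the pair $(V,L+\delta L_2)$ is log canonical, and $K_V+L+\delta L_2\sim_\Q\delta L_2$ is nef. By Theorem \ref{t_classical}, $L_2$ is semi-ample.
\end{proof}

\begin{proposition}\label{p_leaf}
Let $(X',\F')$ be a minimal model such that $K_{\F'}-\epsilon N$ is nef for some $\epsilon>0$. Suppose that $N\equiv cL$, where $L$ is a compact leaf and $c>0$.

Then there is a dominated fibration of $X'$, possibly onto a point, on whose general fibre $N$ is numerically semi-ample.
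\end{proposition}
\begin{proof}
The steps of the MMP are $L$-trivial and $(K_X+L)$-negative. Hence the strict transform $L'$ is Cartier and nef, $(X',L')$ is plt, $L'$ has canonical singularities, and $N-L'$ is trivial on $L'$.

Suppose that $K_{X'}+L'$ is nef. Then it is semi-ample. The associated fibration is dominated, because $K_{X'}+L'\equiv K_{\F'}+(1/c-1)N$. Let $V$ be a general fibre. If $L'|_V=0$, there is nothing to prove. Otherwise $c>1$, since $K_{\F'}-\epsilon N$ restricts to $(c-\epsilon c-1)L'|_V$. We conclude by Lemma \ref{l_cy}, applied with the line bundle $N-L'$.

\medskip

Otherwise, let $\pi\colon X'\to Y$ be the contraction of a $(K_{X'}+L')$-negative extremal ray. This ray is $K_{X'}$-negative, hence $N$-positive. So the fibres of $\pi$ have dimension at most one, and $\pi$ is finite on $L'$.

Suppose that $\pi$ is divisorial. Its centre has codimension two and both varieties are terminal, so a general contracted curve $C$ has $K_{X'}\cdot C=-1$. This contradicts $L'\cdot C\ge1$.

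Suppose that $\pi$ is small. Let $L^+$ be the transform of $L'$ on the flip $X^+$. It contains the flipped curves, so the birational morphism $\mu\colon L^+\to L'$ is not an isomorphism. As $L'$ is canonical, the $\mu$-exceptional divisor $(K_{X^+}+L^+)|_{L^+}-\mu^*K_{L'}$ is effective. It is also $\mu$-ample, which contradicts the negativity lemma.

Thus the general fibre of $\pi$ is a rational curve on which $L'$ has degree one. By \cite[Proposition 4.10]{AD14}, $\pi$ is a $\mathbb P^1$-bundle with section $L'$. The degree of $N$ on the fibres is $c$, and $c\ge3$ since $K_{\F'}-\epsilon N$ is nef. Let $T\sim N+K_{X'/Y}$ be the tangency divisor between $\F'$ and the fibres. It does not contain $L'$ and its class is trivial on $L'$, so it is disjoint from $L'$.

The fibrewise barycentre of $T$ is a section $L_2$ of the affine bundle $X'\setminus L'$. So $X'\setminus L'$ is the total space of a line bundle $M\equiv0$, and $L_2\sim L'+\pi^*M$. We claim that $M$ is torsion. The coefficients of the equation of $T$ are sections of multiples of $M$, so the claim is clear unless $T=(c-2)L_2$.

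In that case $N|_{L_2}=(c-1)M$. Along $L_2$ the foliation contains the direction of the fibres. By Theorem \ref{t_cs}(1), it is therefore transverse to $L_2$ outside a subset of codimension two in $L_2$. It induces a foliation on a resolution of $L_2$ whose conormal bundle is $(1-c)M$ plus an effective exceptional divisor. A pseudo-effective conormal bundle of numerical dimension zero has Iitaka dimension zero \cite{Tou16}, and the claim follows. Hence $L'\sim_\Q L_2$ is semi-ample, and we take the fibration onto a point.
\end{proof}

\section{Foliations of modular type}

Let $Z=\DD^m/\Gamma$, where $m\geq 1$ and $\Gamma$ is an irreducible torsion free lattice. Let $e_j\subset\Omega^1_Z$ be the line bundle generated by $dz_j$, and set $P:=e_2+\dots+e_m$.

\begin{lemma}\label{l_P}
The class $P$ is big on every projective subvariety $Z'\ne Z$. In particular, if $Z$ is compact and $m\ge2$, then $\kappa(P)=-\infty$.
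\end{lemma}
\begin{proof}
The class $P$ is represented by a semi-positive form whose kernel is spanned by $\partial/\partial z_1$. If $P|_{Z'}$ is not big, then $Z'$ is a union of images of discs $\DD\times\{{\rm pt}\}$. These are dense in $Z$ because $\Gamma$ is irreducible. The last claim follows, since $P\not\equiv0$ and $P^m=0$.
\end{proof}

\begin{proposition}\label{p_modular}
Suppose that $K_\F$ is pseudo-effective and does not dominate $-N$.

Then a finite \'etale cover of $X$ is birational to $X_0\times Z$, where $Z=\DD^m/\Gamma$ is compact, $m\ge1$ and $\kappa(X_0)\ge0$. Moreover, $\F$ is given by $dz_1=0$ and $N=-e_1$.
\end{proposition}
\begin{proof}
The class $N$ is not pseudo-effective, so $-N$ is nef by Proposition \ref{p_normal}. We replace $X$ by finite \'etale covers without further mention.

\medskip

\emph{Step 1.} We construct $\Psi\colon X\to Z$ such that $dz_1$ generates the conormal bundle of $\F$ and $K_\F\succeq P$. If $\F$ is algebraically integrable, then its space of leaves is a hyperbolic orbifold curve. We take for $Z$ a smooth curve covering it, so that $m=1$ and $P=0$.

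Otherwise we use Touzet's theorem \cite{Tou16}, in the form of \cite[Theorem D and \S2]{PRT22}. The foliation has a unique transverse hyperbolic structure. This structure has neither poles nor ramification, since $\Neg(-N)=0$, and it is the pull-back of $z_1$ by a morphism $\Psi\colon X\to Z$ with $m\ge2$. We choose $m$ minimal.

The image $\Gamma_0$ of $\pi_1(X)$ in $\Gamma$ is not virtually solvable, as $e_1\not\equiv0$ on $X$. The projections of $\Gamma$ are injective, so no $z_j$ is constant on $X$. Suppose that $dz_j\wedge dz_1=0$ on $X$ for some $j\ge2$. By uniqueness, the first and $j$-th projections of $\Gamma_0$ are conjugate. By Margulis' theorem, $\Gamma$ comes from a quaternion algebra over a totally real field, and the factors correspond to its split places. Two of these places then agree on the invariant trace field $k_0$ of $\Gamma_0$. A finite index subgroup of $\Gamma_0$ lies in the lattice defined by an order of its invariant quaternion algebra over $k_0$, cf.\ \cite{MR03}. Keeping one coordinate for each split place of $k_0$ lowers $m$, a contradiction.

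So $e_j$ is a subsheaf of $\Omega^1_\F$ for all $j\ge2$, and $K_\F\succeq P$ by Lemma \ref{l_slope}.

\medskip

\emph{Step 2.} Our hypothesis has the following consequence.
\begin{itemize}
\item[$(*)$] If $W\to T$ is a surjective morphism over $Z$ from a model of $X$ to a projective variety, then $K_W+N$ dominates no big divisor on $T$.
\end{itemize}
By $(*)$ and Lemma \ref{l_P}, $\Psi$ is surjective. So $Z$ is compact and $K_\F=K_{X/Z}+P$. The components of a general fibre have pseudo-effective canonical class, so they have good minimal models.

Let $T\to Z$ be generically finite, with $T$ smooth, and let $R\ge0$ be a divisor on $T$ whose image contains a divisor. Then $P^{m-1}\cdot R>0$ by Lemma \ref{l_P}. The holomorphic Morse inequality gives $\operatorname{vol}(P+\delta R)\ge m\delta P^{m-1}\cdot R+O(\delta^2)$, so $P+R$ is big.

Apply this to a resolution $T$ of the Stein factorisation of $\Psi$. We have $K_W+N=K_{W/T}+P+K_{T/Z}$, and $K_{W/T}$ is $\Q$-effective by Theorem \ref{t_kaw}(2). By $(*)$ and purity of the branch locus, the Stein factorisation is \'etale over $Z$. So we may assume that $\Psi$ is a fibration. Let $X_z$ be a general fibre.

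Let $W\to Y$ be the Iitaka fibration of $K_{X/Z}$ and let $A$ be ample on $Y$. Then $K_\F\succeq A+P$. If $W\to Y\times Z$ were not surjective, then $A+P$ would be big on its image by Lemma \ref{l_P}, contradicting $(*)$. So $X_z$ dominates $Y$, and $\kappa(K_{X/Z})\le\kappa(X_z)$. Theorem \ref{t_kaw}(2) gives $\Var(\Psi)=0$.

\medskip

\emph{Step 3.} We show that $X$ is birational over $Z$ to $(X_0\times Z_1)/\Phi$, where $\Phi$ is a finite group acting faithfully on $X_0$ and $Z_1\to Z$ is a normal Galois cover with group $\Phi$.

Take a polarised minimal model of the generic fibre over $K:=\CC(Z)$. Over $\overline K$ it is isomorphic in codimension one to a $\Q$-factorial minimal model defined over $\CC$. Being the ample model of a big numerical class on the latter, it is itself defined over $\CC$. So it is a twisted form of a complex variety $X_0$ with a numerical polarisation, given by a torsor $Q$ under their automorphism group $\mathbf G$.

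As $X_0$ is not uniruled, $\mathbf G^0$ is an abelian variety. Write $\mathbf G=\mathbf G^0\Phi$ with $\Phi$ finite \cite{Bri15}. Then $Q/\Phi$ is a torsor under an abelian variety over $K$, so it has finite order. After enlarging $\Phi$ by a suitable torsion subgroup $\mathbf G^0[r]$, the quotient $Q/\Phi$ has a $K$-point. Thus the structure group reduces to $\Phi$. We shrink $\Phi$ to make $Z_1$ connected, and we replace $X_0$ by an equivariant resolution.

\medskip

\emph{Step 4.} It remains to show that $Z_1\to Z$ is \'etale. A non-zero $\Phi$-invariant section of some $kK_{X_0}$ defines a rational section $s$ of $kK_{X/Z}$, which is regular on the generic fibre.

Let $\Sigma\subset X$ be a prime divisor not dominating $Z$. Choose a model of $Z$ on which $\Sigma$ is centred at a divisor $R=\{t=0\}$. Let $a\geq0$ be the discrepancy of $R$ over $Z$, let $\mu:=\operatorname{ord}_\Sigma t$, and let $\Omega$ be a local volume form at the generic point of $R$. Let $R_1$ be the reduced preimage of $R$ in the normalisation of this model in $\CC(Z_1)$.

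Over the generic point of $R$, the form $s\cdot(\Omega/t)^k$ pulls back to a logarithmic pluricanonical form with poles along the smooth divisor $X_0\times R_1$. Its order along $\Sigma$ is therefore at least $-k$, with equality only if $\Sigma$ is the image of $X_0\times R_1$. In that case $\mu$ is the ramification index over $R$, because $\Phi$ acts faithfully on $X_0$. It follows that
\[
\operatorname{ord}_\Sigma s\ge k\bigl(\mu(1+a)-1\bigr)\ge0,
\]
and that this order vanishes only if $R$ is a divisor on $Z$ outside the branch locus.

So if $R_0\subset Z$ is a branch divisor, then $K_{X/Z}\succeq R_0$ and $K_\F\succeq P+R_0$. This contradicts $(*)$. Hence $Z_1\to Z$ is \'etale, and $X\times_ZZ_1$ is the required cover.
\end{proof}

\section{Running the MMP}

\subsection{Minimal models}

\begin{theorem}\label{t_mm}
If $K_\F$ is pseudo-effective, then some $K_\F$-MMP ends with a minimal model.
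\end{theorem}
\begin{proof}
Let $\Lambda=0$ if $N$ is nef, and let $\Lambda$ be given by Proposition \ref{p_normal} otherwise. Then $M:=N+\Lambda$ is nef and $K_X+M=K_\F+\Lambda$.

We claim that, at every stage $X_i$ of a $K_\F$-MMP, every $K_{\F_i}$-negative extremal ray $R$ is $\Lambda$-trivial. By induction $\Lambda$ descends to a nef line bundle on $X_i$. The contraction $X_i\to Y$ of $R$ is birational and $K_{X_i}$-negative, so $Y$ carries a klt pair. If $W$ is a common model of $X$ and $X_i$, then the fibres of $W\to Y$ are rationally chain connected \cite{HM07}. Hence $R$ is spanned by the image of a rational curve in $W$, and the claim follows.

Thus at each stage $K_{\F_i}$ and $K_{\F_i}+\Lambda$ have the same negative extremal rays, and the same flips. We conclude by Theorem \ref{t_classical}(2).
\end{proof}

\subsection{Semi-ampleness}

\begin{lemma}\label{l_perturb}
Let $(X',\F')$ be a minimal model. If $K_\F+tN$ is $\Q$-effective for some rational $t>0$, then $K_{\F'}+\epsilon N$ is nef for all small $\epsilon>0$.
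\end{lemma}
\begin{proof}
We may assume that $N\not\equiv0$. Write $K_\F+tN\sim_\Q\Delta+\Delta_0$ with $\Delta,\Delta_0\ge0$, where $\Delta_0$ is supported on compact leaves and no component of $\Delta$ is invariant. Then $\Delta_0$ is nef and numerically proportional to $N$.

Let $L_x$ be the germ of the leaf through $x\in X$. The function $\operatorname{mult}_x(\Delta|_{L_x})$ is finite and upper semi-continuous, hence bounded. So there is a rational $\delta>0$ such that all the pairs $(L_x,\delta\Delta|_{L_x})$ are klt. By inversion of adjunction and \cite[Lemma 3.2]{CS26}, $(\F,\delta\Delta)$ is log canonical.

The steps of the MMP are $N$-trivial, so they are $(K_\F+\delta\Delta)$-negative. Hence $(\F',\delta\Delta')$ is log canonical, where $\Delta'$ is the transform of $\Delta$. On a curve tangent to $\F'$, the class $K_{\F'}+\delta\Delta'$ has the same degree as $(1+\delta)K_{\F'}$. By Theorem \ref{t_cs}(3) it is nef. Adding the transform of $\delta\Delta_0$ shows that $(1+\delta)K_{\F'}+\delta tN$ is nef.
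\end{proof}

\begin{theorem}\label{t_big}
If $K_\F$ is big, then the $K_\F$-MMP ends with a model on which $K_{\F'}$ is semi-ample.
\end{theorem}
\begin{proof}
A minimal model exists by Theorem \ref{t_cs}. By Lemma \ref{l_perturb}, the class $aK_{\F'}-K_{X'}=(a-1)K_{\F'}+N$ is nef and big for $a\gg0$. The base point free theorem applies.
\end{proof}

\begin{proposition}\label{p_dominated}
Let $(X',\F')$ be a minimal model. Suppose that $K_\F\succeq-N$ and that $K_{\F'}-\epsilon N$ is nef for some $\epsilon>0$.

Then $K_{\F'}$ is semi-ample.
\end{proposition}
\begin{proof}
Note that $K_\F\succeq\pm N$. Products and Stein factorisations of dominated maps are dominated. So there is a dominated fibration $\varphi\colon W\to B$ through which every dominated map factors rationally. We take $B$ smooth and $W$ a common model of $X$ and $X'$. Let $A$ be ample on $B$ and let $G$ be a very general fibre.

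We claim that $G$ is $N$-special. Otherwise, for some $k$ and $l$, the dimension of the space of sections of $\mathcal T:=(\Omega^1_{W/B})^{\otimes k}\otimes\cO(lN)$ on the generic fibre exceeds the rank $r$ of the subsheaf they generate. By Cramer's rule, two sections of $\bigwedge^r\mathcal T$ on the generic fibre have a ratio $f\in\CC(W)\setminus\CC(B)$. Over the generic point of $B$, the wedge product with a rational volume form of $B$ embeds $\Omega^1_{W/B}$ in $\Omega_W^{\dim B+1}$. So $f$ is the ratio of two sections of a line subsheaf of $(\Omega^1_W)^{\otimes k'}\otimes\cO(l'N+jA)$, for some $k'$, $l'$ and $j>0$. Pushing forward to $X$ and using Lemma \ref{l_slope}, we see that $f$ defines a dominated map. This contradicts the choice of $\varphi$.

Next we claim that $N|_G\equiv0$. Otherwise Lemma \ref{l_spread} gives a compact leaf $L$. By Proposition \ref{p_affine}, $N|_G$ is nef, so $N\equiv cL$ with $c>0$. By the choice of $\varphi$, the variety $G$ maps into a general fibre of the fibration given by Proposition \ref{p_leaf}. Hence $N|_G$ is numerically semi-ample, which contradicts Proposition \ref{p_affine}.

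In fact $N|_G$ is torsion. If $\omega|_G\ne0$, this follows from Lemma \ref{l_special}(3). Otherwise $\omega$ maps $-N|_G$ non-trivially to the conormal bundle of $G$, which is trivial.

Write $K_W+N=K_{\F'}+E$, where $E\ge0$ since $X'$ is terminal. Then $K_G\sim_\Q(K_{\F'}+E)|_G$ is pseudo-effective, while $\kappa(G)\le0$. By Theorem \ref{t_classical}, $K_G\sim_\Q\Neg(K_G)$. As $K_{\F'}$ is nef, we have $\Neg(K_G)\le E|_G$, and so $K_{\F'}|_G\sim_\Q0$.

After birational modifications we may assume that $\varphi$ is equidimensional, with $W$ normal and $B$ smooth. The nef class $K_{\F'}$ is $\Q$-linearly equivalent to a vertical divisor. By Zariski's lemma, $K_{\F'}\sim_\Q\varphi^*D$ for a $\Q$-divisor $D$ on $B$. Since $\varphi$ is dominated, $\kappa_\sigma(K_{\F'})=\kappa_\sigma(K_\F)\ge\dim B$, so $D$ is big.

The class $N$ is also $\Q$-linearly equivalent to a vertical divisor, so $jA\pm N$ are $\Q$-effective for large $j$. Therefore
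\[
\kappa(K_{\F'}+tN)=\kappa_\sigma(K_{\F'}+tN)=\dim B
\]
for small rational $t>0$. By Lemma \ref{l_perturb}, the class $aK_{\F'}-K_{X'}$ is nef and abundant for $a\gg0$. We conclude by Theorem \ref{t_kaw}(1).
\end{proof}

\begin{theorem}\label{t_main}
Some $K_\F$-MMP $X\dashrightarrow X'$ terminates. If $K_\F$ is not pseudo-effective, it ends with a Mori fibre space. Otherwise $K_{\F'}$ is nef, and either $K_{\F'}$ is semi-ample or $\F$ is of modular type. Every foliation of modular type has $\kappa(K_\F)=-\infty$.
\end{theorem}
\begin{proof}
The canonical class of the foliation $dz_1=0$ on $X_0\times Z$ is $K_{X_0}+P$. If $m\ge2$, no positive multiple of it has a section, by Lemma \ref{l_P}. Plurigenera are birational invariants of smooth foliations, so the last claim holds. By Theorems \ref{t_cs} and \ref{t_mm}, we may now assume that $(X',\F')$ is a minimal model. By Proposition \ref{p_dominated}, only two cases remain.

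\medskip

Suppose first that $K_\F$ does not dominate $-N$, and apply Proposition \ref{p_modular}. If $m\ge2$, then $\F$ is of modular type. If $m=1$, replace $X_0$ by a good minimal model. The \'etale cover of $X$ induces a cover $X_1'\to X'$ which is \'etale in codimension one, so $X_1'$ is terminal. On a common model $W$ we have
\[
K_W+N\sim_\Q K_{\F'}+E_1\sim_\Q K_{X_0}+E_2,
\]
where $E_1,E_2\ge0$ are exceptional over $X_1'$ and $X_0\times Z$ respectively. The negativity lemma gives $E_1=E_2$. Hence $K_{\F'}$ is semi-ample.

\medskip

Suppose now that $K_{\F'}-\epsilon N=(1-\epsilon)K_{\F'}+\epsilon K_{X'}$ is not nef for any $\epsilon>0$. By the bound on lengths in Theorem \ref{t_kaw}(3), there is a $K_{X'}$-negative extremal ray which is $K_{\F'}$-trivial. On this ray $N\equiv-K_{X'}$, so its contraction $\pi\colon X'\to Y$ has fibres of dimension at most one. By \eqref{e_rat} and Theorem \ref{t_kaw}(3), $\pi$ is not birational.

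Thus $N$ has degree two on a general fibre, which is therefore everywhere transverse to $\F'$. Over the smooth locus of $Y$ the morphism $\pi$ is flat, and the components of its fibres are rational. By \eqref{e_rat} these fibres are irreducible and generically reduced. They are not tangent to $\F'$, since $N$ is positive on them. Hence $T_{\F'}\to\pi^*T_Y$ is an isomorphism in codimension one.

The variety $Y$ is $\Q$-factorial and klt \cite{Fuj99}, and we have shown that $K_{\F'}\sim_\Q\pi^*K_Y$. So $K_Y$ is nef, and it is semi-ample by Theorem \ref{t_classical}.
\end{proof}

\subsection{Higher co-rank}

\begin{example}\label{ex}
Let $Z=\DD^2/\Gamma$ be compact, with $\Gamma$ irreducible. After shrinking $\Gamma$, we may assume that $K_Z=e_1+e_2$ is very ample \cite{Yeu00}. Let $Y:=\mathbb P_Z(\cO\oplus e_1)$, and let $\Sigma=\{\sigma=0\}$ be the section with normal bundle $e_1$. The Bott connection on $e_1$ lifts the foliation $dz_1=0$ to a nowhere vanishing section $\xi$ of $T_Y\otimes e_2$.

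Set $M:=e_2+\Sigma$. This class is nef and big, and $H^0(Y,M)$ surjects onto $H^0(\Sigma,K_Z)$. Choose $s_1,s_2,s_3\in H^0(Y,M)$ with no common zero on $\Sigma$. Let $A$ be an abelian threefold with a basis of vector fields $\partial_1,\partial_2,\partial_3$. Then $\sigma\xi+\sum s_i\partial_i$ vanishes nowhere on $Y\times A$.

We obtain a smooth rank one foliation with nef and abundant canonical class $M$. Its canonical ring is
\[
\bigoplus_{0\le i\le k}H^0(Z,ie_1+ke_2).
\]
The summands with $i=0<k$ vanish by Lemma \ref{l_P}, whereas $ie_1+ke_2$ is ample for all $i,k>0$. So the bidegrees which occur do not span a closed cone, and the ring is not finitely generated.
\end{example}

\end{document}
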